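\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\ov}{\operatorname{ov}}
\newcommand{\ncl}[1]{\langle\!\langle#1\rangle\!\rangle}
\setlist{nosep,leftmargin=2.6em}
\title{A sofic Tarski monster and strong convergence without exactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a sofic Tarski monster. Every non-cyclic torsion-free cubulated hyperbolic group has a simple non-amenable quotient whose proper nontrivial subgroups are all infinite cyclic, which is locally embeddable into finite groups, and whose reduced $C^*$-algebra is MF. The main geometric step is a change of cubulation: given an element of infinite order, we cubulate the group so that no nontrivial power of that element preserves a hyperplane. We also construct a finitely generated residually finite torsion group which does not embed coarsely into Hilbert space, although its regular representation is a strong limit of representations with finite image. In particular, an MF reduced group $C^*$-algebra need not be exact.
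\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the finite approximation of groups built by iterated small cancellation. The best known of these groups are the \emph{Tarski monsters}, the infinite simple groups all of whose proper subgroups are cyclic. Ol'shanski\u{\i} constructed the first ones, which are torsion-free, in 1979 \cite{Ols79}. We answer the following question: ``Can a Tarski monster be sofic?'' For sofic groups, and for the stronger property LEF of local embeddability into finite groups, see \cite{Pes08}.

Tarski monsters can be obtained as limits of hyperbolic groups \cite{Ols93,OOS09}, so an affirmative answer would follow if all hyperbolic groups were sofic. That route is now closed. There are non-sofic hyperbolic groups \cite{ST26}, and Ersoy has constructed non-sofic Tarski monsters \cite{Ers26}. To our knowledge no Tarski monster has been shown to be sofic, or even hyperlinear.

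There is a parallel question about norms. Haagerup--Thorbj{\o}rnsen \cite{HT05} approximated the regular representation of a free group strongly by finite-dimensional representations, so that its reduced $C^*$-algebra is MF. Magee--Thomas \cite{MT23} extended this to virtually special groups, and Gao--Kunnawalkam Elayavalli--Manzoor--Patchell \cite{GKMP26} obtained representations with finite image. These groups are exact, and the non-amenable ones contain free subgroups. We show that neither feature is necessary.

Our method is to perform every step of an infinite small cancellation construction inside the class of cubulated hyperbolic groups. Agol's theorem \cite{Ago13} and the results just cited give finite models at each stage. Relations pass to the limit automatically. Reduced norms pass to it by a theorem of Alekseev--Finn-Sell \cite{AFS26}, provided the stages are far enough apart.

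\begin{introtheorem}[Theorem~\ref{thm:tarski}]\label{intro:tarski}
Every non-cyclic torsion-free cubulated hyperbolic group, for instance the free group of rank two, has a quotient $G$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $G$ is simple and non-amenable, and every proper nontrivial subgroup is infinite cyclic.
\item $G$ is LEF, hence sofic and hyperlinear.
\item $C^*_rG$ is MF.
\end{enumerate}
\end{introtheorem}

In particular, a sofic Noetherian group need not be virtually polycyclic. Our monsters are torsion-free; the theorem says nothing about those of prime exponent.

To build a monster one must make a given non-cyclic subgroup $H$ surject onto the next quotient, so the new relators are essentially words in $H$. Cubical small cancellation \cite{Wis21,FW24}, as used for example in \cite{Are24}, requires relators that do not run along a hyperplane for long. But $H$ may lie in a hyperplane stabiliser, and the construction has to treat such subgroups too. We resolve this by choosing a new cubulation before each step.

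\begin{introtheorem}[Theorem~\ref{thm:recub}]\label{intro:recub}
Let $\Gamma$ be a cubulated hyperbolic group and let $h\in\Gamma$ have infinite order. Then $\Gamma$ acts properly and cocompactly on a CAT(0) cube complex in which no nontrivial power of $h$ preserves a hyperplane.
\end{introtheorem}

The new walls are assembled from parts of old hyperplanes. The closest earlier construction is the bending of Fioravanti--Hagen \cite{FH21}. Here all conjugates of $h$ must be cut at once. We do this with arbitrarily sparse periodic families of hyperplanes, whose number does not depend on their sparsity.

A Tarski monster has no nontrivial finite-dimensional representation, so the models in Theorem~\ref{intro:tarski} satisfy its relations only asymptotically. Dehn filling gives examples with genuine representations.

\begin{introtheorem}[Theorem~\ref{thm:torsion}]\label{intro:torsion}
There is a finitely generated residually finite torsion group $G$ which does not embed coarsely into Hilbert space and has finite-dimensional unitary representations $\pi_m$ with finite image such that
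\[
 \|\pi_m(a)\|\longrightarrow\|\lambda_G(a)\|\qquad(a\in\C G).
\]
In particular, $C^*_rG$ is MF and is not exact.
\end{introtheorem}

Residually finite non-exact groups are due to Osajda \cite{Osa18}, and we use his device of passing to covers of the relator graphs in order to retain finite quotients. Torsion groups containing expanders are due to Coulon--Gruber \cite{CG19}. The obstruction to coarse embedding in Theorem~\ref{intro:torsion} is a relative expander in the sense of Arzhantseva--Tessera \cite{AT15}.

\subsection*{Conventions}
A \emph{marked group} is a quotient of the free group $F=F(S)$ on a fixed finite set. Elements of $F$ and $\C F$ are evaluated in marked groups without change of notation. A group is \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. The regular representation of $G$ is $\lambda_G$. Representations $\pi_m$ \emph{converge strongly} to it if the limit relation in Theorem~\ref{intro:torsion} holds. A $C^*$-algebra is \emph{MF} if it embeds in $\prod_mM_{n_m}(\C)/\bigoplus_mM_{n_m}(\C)$ for some sequence $(n_m)$.

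\section{Lacunary limits of cubulated groups}

\begin{definition}\label{def:lac}
Let $G_1\to G_2\to\cdots$ be surjections of marked groups, with $G_m$ being $\delta_m$-hyperbolic, $\delta_m\ge1$. We call this chain \emph{lacunary} if there is a nondecreasing sequence $r_m\ge m\delta_m$ such that $G_m\to G_{m+1}$ kills no nontrivial element of length at most $r_m$.
\end{definition}

The map from $G_m$ to the direct limit $G$ then kills no such element either. Thus $G$ is lacunary hyperbolic in the sense of \cite{OOS09}, and the next theorem applies.

\begin{theorem}[{\cite[Theorem 5.5(2)]{AFS26}}]\label{thm:afs}
For a lacunary chain with limit $G$, one has $\|\lambda_{G_m}(a)\|\to\|\lambda_G(a)\|$ for every $a\in\C F$.
\end{theorem}

We use the following known properties of the approximating groups.

\begin{theorem}\label{thm:special}
Let $\Gamma$ be a hyperbolic group acting properly and cocompactly on a CAT(0) cube complex $X$.
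\begin{enumerate}[label=(\roman*)]
\item Some torsion-free normal subgroup $\Gamma_1$ of finite index has special quotient $\Gamma_1\backslash X$ \cite{Ago13}. In particular, each $\Gamma_1$-orbit of hyperplanes consists of pairwise disjoint hyperplanes and has an invariant co-orientation.
\item Quasiconvex subgroups of $\Gamma$, and products of two of them, are closed in the profinite topology \cite{HW08,Min06}. In particular, $\Gamma$ is residually finite.
\item There are finite-dimensional unitary representations of $\Gamma$ with finite image which converge strongly to $\lambda_\Gamma$.
\end{enumerate}
\end{theorem}

Assertion (iii) is proved in \cite{GKMP26} for right-angled Artin groups. It passes to subgroups by restriction and to finite-index overgroups by induction, and $\Gamma_1$ embeds in a right-angled Artin group \cite{HW08}.

Enumerate $\mathbb Q[i]F$ as $a_1,a_2,\dots$. An \emph{$m$-model} of a marked group $\Gamma$ is a finite-dimensional unitary representation $\pi$ with finite image such that
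\[
 \bigl|\,\|\pi(a_k)\|-\|\lambda_\Gamma(a_k)\|\,\bigr|<1/m\qquad(k\le m).
\]

\begin{proposition}\label{prop:limit}
Let $G$ be the limit of a lacunary chain of cubulated groups $G_m$. Then $G$ is LEF and $C^*_rG$ is MF. If $\pi_m$ is an $m$-model of $G_m$ for each $m$, then $\|\pi_m(a)\|\to\|\lambda_G(a)\|$ for all $a\in\C F$.
\end{proposition}

\begin{proof}
Each ball of $G$, with its partial multiplication, is a ball of some $G_m$, and so embeds in a finite quotient of $G_m$. Hence $G$ is LEF. The last assertion follows from Theorem~\ref{thm:afs} for the elements $a_k$, and by $\ell^1$-approximation for all $a$. Models exist by Theorem~\ref{thm:special}(iii). Therefore $\lambda_G(a)\mapsto[(\pi_m(a))_m]$ is a well-defined isometric $*$-homomorphism, and it extends to the required embedding of $C^*_rG$.
\end{proof}

\section{Cubulations transverse to an element}\label{sec:recub}

In this section $\Gamma$ and $X$ are as in Theorem~\ref{thm:special}, and $o$ is a fixed vertex. We use the graph metric $d$ on vertices. Distances involving hyperplanes are measured from the vertex sets of their carriers. A family of hyperplanes is \emph{$R$-separated} if distinct members are at distance at least $R$, and \emph{periodic} if a finite-index subgroup preserves it.

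A hyperplane $V$ \emph{cuts} $g\in\Gamma$ if $g^no$ and $g^{-n}o$ lie on opposite sides of $V$ for large $n$, at distances from $V$ tending to infinity. Every element of infinite order is cut by some hyperplane: it suffices to take one which it skewers \cite[\S2]{CS11}.

\subsection{Sparse families of hyperplanes}

\begin{lemma}\label{lem:sep}
For every hyperplane $V$ and every $R$ there is a finite-index normal subgroup $\Gamma'\lhd\Gamma$ whose orbits in $\Gamma V$ are $R$-separated. If $d(o,V)\ge R$, we can also arrange that all members of $\Gamma'V$ are at distance at least $R$ from $o$.
\end{lemma}

\begin{proof}
The stabiliser $K$ of $V$ is quasiconvex and acts cocompactly on $V$. The elements $g\notin K$ with $d(V,gV)<R$ therefore form finitely many double cosets $KgK$. Those with $d(o,gV)<R$ form finitely many cosets $gK$. By Theorem~\ref{thm:special}(ii) we can choose $\Gamma'$ so that $K\Gamma'$ misses all of them.
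\end{proof}

\begin{lemma}\label{lem:sparse}
Let $h\in\Gamma$ have infinite order. There is an integer $n$ such that, for every $R\in\N$, there are periodic $R$-separated families $\F_1,\dots,\F_n$ with the following properties. Every conjugate of $h$ is cut by a member of $\bigcup_i\F_i$, and every member is at distance at least $R$ from $o$.
\end{lemma}

\begin{proof}
We first construct a height function along which $h$ drifts. Take $\Gamma_1$ from Theorem~\ref{thm:special}(i), a hyperplane $V$ cutting $h$, and a positive power $a\in\Gamma_1$ of $h$. Co-orient $\Gamma_1V$ invariantly, so that $a^jo$ is on the positive side of $V$ for large $j$. Let $K$ be the stabiliser of $V$ in $\Gamma_1$, and let $g_1V,\dots,g_lV$, with $g_i\in\Gamma_1$, be the members of $\Gamma_1V$ separating $o$ from $ao$. As $\langle a\rangle K$ is profinitely closed, there is a finite-index subgroup $\Gamma_0\le\Gamma_1$, normal in $\Gamma$, such that
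\[
 g_i\in\langle a\rangle K\Gamma_0\quad\Longrightarrow\quad g_i\in\langle a\rangle K .
\]
A member of $\Gamma_0V$ separating $a^jo$ from $a^{j+1}o$ has the form $a^jg_iV$, with $g_i\in\langle a\rangle K\Gamma_0$. It therefore belongs to $\langle a\rangle V$.

Let $\beta(x)$ be the signed number of members of $\Gamma_0V$ separating $o$ from the vertex $x$. This function is $1$-Lipschitz, and $\beta(\gamma x)=\beta(x)+\phi(\gamma)$ for a homomorphism $\phi\colon\Gamma_0\to\Z$. Let $b=a^t\in\Gamma_0$, with $t>0$. Only hyperplanes $a^jV$ contribute to $\beta(b^Mo)-\beta(b^{-M}o)$. Apart from boundedly many indices $j$ near $\pm tM$, those that contribute have sign $+1$, and they include the $2M-O(1)$ hyperplanes $b^jV$ with $|j|\le M-O(1)$. Hence $\phi(b)>0$.

Members of $\Gamma_0V$ do not cross. So $\beta$ is constant on the positive side of the carrier of each $W\in\Gamma_0V$; call this value $\lev W$. Then
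\begin{equation}\label{eq:lev}
\begin{gathered}
 \lev\gamma W=\lev W+\phi(\gamma),\\
 d(W,W')\ge|\lev W-\lev W'|-1,\qquad d(o,W)\ge|\lev W|-1 .
\end{gathered}
\end{equation}
Put $n=[\Gamma:\Gamma_0]$. None of these choices depends on $R$.

Now fix $R$. By Lemma~\ref{lem:sep} there is $\Gamma_2\lhd\Gamma_0$, of finite index $e$, whose orbits in $\Gamma_0V$ are $R$-separated. Number these orbits $1,\dots,q$, and let $c(W)$ be the number of the orbit of $W$. Choose a prime $p>\max\{e\phi(b),(q+1)(R+1)\}$ and set
\[
 \F=\{W\in\Gamma_0V:\ \lev W\equiv c(W)(R+1)\pmod p\}.
\]
This family is preserved by $\Gamma_2\cap\phi^{-1}(p\Z)$. Two members either lie in one $\Gamma_2$-orbit or have levels differing by at least $R+1$, and all levels have absolute value at least $R+1$. By \eqref{eq:lev}, $\F$ is $R$-separated and stays at distance at least $R$ from $o$.

For $\gamma\in\Gamma_0$, all the hyperplanes $\gamma b^{ej}V$, $j\in\Z$, cut $\gamma h\gamma^{-1}$. They lie in one $\Gamma_2$-orbit, and their levels run through every residue modulo $p$. So one of them belongs to $\F$.

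Finally, let $t_1,\dots,t_n$ represent $\Gamma/\Gamma_0$. Carry out this construction with $R+\max_id(o,t_io)$ in place of $R$, and put $\F_i=t_i\F$.
\end{proof}

\subsection{The complement of a chamber}
Write $(x|y)_v$ for the Gromov product at a vertex $v$. For a small $\eps>0$, depending only on the hyperbolicity constant, the usual chain construction \cite[III.H.3]{BH99} gives for each $v$ a metric $\varrho_v$ on the vertex set with
\begin{equation}\label{eq:visual}
 \varrho_v(x,y)\le e^{-\eps(x|y)_v}\le4\varrho_v(x,y)\qquad(x\ne y).
\end{equation}

\begin{lemma}\label{lem:chamber}
Put $N=4n+5$ and $R_0=\frac2\eps\log\bigl(N(8N+16)\bigr)$. Let $\F_0,\dots,\F_n$ be $R$-separated families, with $R>R_0$. Let $C$ be the set of vertices which no member of these families separates from $o$, and let $Z$ be a connected component of the graph spanned by the remaining vertices. Then
\[
 \operatorname{diam}_{\varrho_v}Z\le Ne^{-\eps d(v,Z)}\qquad\text{for every }v\in C.
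\]
\end{lemma}

\begin{proof}
Write $\varrho=\varrho_v$. Each member of the families bounds a half-space $A$ disjoint from $C$, which we call \emph{outer}. Let $x_A$ be the vertex of $A$ nearest to $v$, and put $r_A=e^{-\eps d(v,x_A)}$. The vertex $x_A$ lies in the carrier of the bounding hyperplane. Convexity gives $(x|y)_v\ge d(v,x_A)$ for $x,y\in A$, so $A$ has $\varrho$-diameter at most $r_A$.

We prove the following by induction on $k$: if $x_0,\dots,x_k$ is an edge path, each $x_i$ lies in an outer half-space $A_i$, and $r=\max_ir_{A_i}$, then
\begin{equation}\label{eq:chain}
 \varrho(x_0,x_k)\le Nr.
\end{equation}
The case $k=0$ is trivial. Consecutive vertices of the path are at $\varrho$-distance at most $r$. With the inductive hypothesis, this gives $\varrho(x_0,x_i)\le(N+1)r$ for all $i$.

Call $A_i$ \emph{large} if $r_{A_i}>r/N$. If $A$ and $A'$ are large, then $\varrho(x_A,x_{A'})\le(2N+4)r$. So either $x_A=x_{A'}$, or \eqref{eq:visual} gives
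\[
 d(x_A,x_{A'})=d(v,x_A)+d(v,x_{A'})-2(x_A|x_{A'})_v
 \le\tfrac2\eps\log\tfrac Nr+\tfrac2\eps\log\bigl((8N+16)r\bigr)=R_0 .
\]
Each family therefore supplies at most one large half-space.

Follow the path from $x_0$. On reaching an index $i$ with $A_i$ large, jump to the last index $j$ with $A_j=A_i$, and continue from $j+1$. There are at most $n+1$ jumps, each of $\varrho$-length at most $r$. The remaining indices form at most $n+2$ subpaths with no large half-space. These are proper subpaths, since some $A_i$ is large, so by induction the endpoints of each are within $N\cdot r/N=r$. At most $2(n+1)$ further edges join these portions. The total is at most $(4n+5)r$, which proves \eqref{eq:chain}.

Every vertex of $Z$ lies in an outer half-space $A$. As $A$ is connected, $A\subseteq Z$ and $r_A\le e^{-\eps d(v,Z)}$. Apply \eqref{eq:chain} to paths in $Z$.
\end{proof}

\subsection{The new cubulation}
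The \emph{frontier} of a partition of the vertex set into two parts is the set of edges joining the parts. We call the partition a \emph{quasiconvex wall} if its frontier is quasiconvex and consists of finitely many orbits under the stabiliser of the partition. It \emph{separates} $\xi,\eta\in\partial\Gamma$ if all vertices in some neighbourhood of $\xi$ lie in one part and all vertices in some neighbourhood of $\eta$ lie in the other. We use the boundary criterion in the following form.

\begin{theorem}[{\cite{Sag97}, \cite[Theorem 1.4 and its proof]{BW12}}]\label{thm:bw}
Suppose that any two distinct points of $\partial\Gamma$ are separated by a member of a $\Gamma$-invariant set of quasiconvex walls. Then $\Gamma$ acts properly and cocompactly on the CAT(0) cube complex dual to a suitable finite union of orbits of these walls.
\end{theorem}

\begin{theorem}\label{thm:recub}
Let $h\in\Gamma$ have infinite order. Then $\Gamma$ acts properly and cocompactly on a CAT(0) cube complex in which no nontrivial power of $h$ preserves a hyperplane.
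\end{theorem}

\begin{proof}
The hyperplanes of a dual complex correspond equivariantly to the walls. By Theorem~\ref{thm:bw}, it is therefore enough to separate given points $\xi\ne\eta$ by a quasiconvex wall preserved by no nontrivial power of a conjugate of $h$.

Take $n$ from Lemma~\ref{lem:sparse}, then a large $R>R_0$, and then the families $\F_1,\dots,\F_n$. As $X$ is finite-dimensional, Ramsey's theorem gives infinitely many pairwise disjoint hyperplanes crossing a geodesic ray from $o$ to $\xi$. Choose one of them, $U$, with $d(o,U)\ge R$. The ray goes arbitrarily deep into the half-space $A$ of $U$ not containing $o$. Hence $A$ contains all vertices in a neighbourhood of $\xi$. By Lemma~\ref{lem:sep}, $U$ belongs to a periodic $R$-separated family $\F_0$ at distance at least $R$ from $o$.

Define $C$ as in Lemma~\ref{lem:chamber}, and let $Z$ be the component containing $A$. We show that the partition $\{Z,Z^c\}$ is as required.

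Since $d(o,Z)\ge R$, Lemma~\ref{lem:chamber} and \eqref{eq:visual} give $(x|y)_o\ge R-\eps^{-1}\log(4N)$ for distinct $x,y\in Z$. The constant $N$ is independent of $R$. For $R$ large in terms of $\xi$ and $\eta$, it follows that $Z$ does not accumulate at $\eta$. So the partition separates $\xi$ and $\eta$.

Let $\Gamma'$ be a finite-index subgroup preserving all the families. Translates of $C$ under $\Gamma'$ are equal or disjoint, so the stabiliser $L$ of $C$ in $\Gamma'$ acts cocompactly on $C$. It permutes the complementary components. Every frontier edge has an endpoint in $C$, and an element of $L$ taking one frontier edge to another preserves $Z$. Hence the stabiliser of the partition has finitely many orbits on the frontier.

Let $x,y\in C$ be adjacent to $x',y'\in Z$, and let $v$ be a vertex on a geodesic from $x$ to $y$. Then $v\in C$ by convexity, and $(x'|y')_v\le2$. If $x'=y'$, then $d(v,Z)\le2$. Otherwise Lemma~\ref{lem:chamber} gives $e^{-2\eps}\le4Ne^{-\eps d(v,Z)}$. In both cases $v$ is at bounded distance from $Z$, hence from the frontier. So the frontier is quasiconvex.

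Finally, if a nontrivial power of a conjugate $g$ of $h$ preserved the partition, it would have an orbit within distance $1$ of $C$. This is impossible, since some member of the families cuts $g$ and $C$ lies on one side of it.
\end{proof}

\section{Tarski monsters}

\subsection{Two small cancellation theorems}
Let $\Gamma$ be a non-cyclic torsion-free hyperbolic group acting properly and cocompactly on a CAT(0) cube complex $X$. In this section $X$ carries its CAT(0) metric. Write $\|w\|$ for the translation length of $w\in\Gamma$, and $\ov_D(A,A')$ for the diameter of the intersection of the $D$-neighbourhoods of $A$ and $A'$.

The first theorem is the standard small cancellation theorem over hyperbolic groups. For (i) and (ii) see \cite{Del96} and \cite[Theorem 2 and its proof]{Ols93}. For (iii) see \cite{Cou11}.

\begin{theorem}\label{thm:sc}
For each finite $B\subseteq\Gamma\setminus\{1\}$ there are $D,\mu,T>0$ with the following property. Let $w$ have axis $\ell$, with $\|w\|\ge T$ and $\ov_D(\ell,g\ell)\le\mu\|w\|$ for all $g\notin\langle w\rangle$. Put $\bar\Gamma=\Gamma/\ncl w$. Then:
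\begin{enumerate}[label=(\roman*)]
\item $\bar\Gamma$ is torsion-free and hyperbolic;
\item each $b\in B$ has nontrivial image, whose centraliser is the image of $C_\Gamma(b)$;
\item attaching a $2$-cell along $w$ to a $K(\Gamma,1)$ gives a $K(\bar\Gamma,1)$.
\end{enumerate}
\end{theorem}

Suppose that $\tilde Y\subseteq X$ is a $w$-invariant convex subcomplex and that $Y=\langle w\rangle\backslash\tilde Y$ is compact. Then $Y$ deformation retracts to a closed geodesic of length $\|w\|$. Its \emph{pieces} are the nearest-point projections to $\tilde Y$ of the translates $g\tilde Y$, $g\notin\langle w\rangle$, and of the carriers of hyperplanes disjoint from $\tilde Y$.

\begin{theorem}[{Futer--Wise \cite[Theorem 3.5]{FW24}}]\label{thm:fw}
Suppose that all pieces have diameter less than $\|w\|/20$. Suppose also that each hyperplane $U$ of $Y$ has an embedded carrier of diameter less than $\|w\|/20$, and that $Y\setminus U$ is contractible. Then $\Gamma/\ncl w$ is cubulated.
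\end{theorem}

\subsection{Adding a generator to a subgroup}

\begin{proposition}\label{prop:step}
Let $H\le\Gamma$ be non-cyclic, let $s\in\Gamma$, and let $B\subseteq\Gamma\setminus\{1\}$ be finite. There is $w\in\Gamma$ such that $\bar\Gamma=\Gamma/\ncl w$ is cubulated, conclusions (i)--(iii) of Theorem~\ref{thm:sc} hold, and the image of $s$ lies in the image of $H$.
\end{proposition}

\begin{proof}
Choose $h\in H\setminus\{1\}$ and replace $X$ by the complex of Theorem~\ref{thm:recub}. Let $E$ be the maximal cyclic subgroup containing $h$, which is malnormal, and let $A$ be an axis of its generator. For each $D$,
\begin{equation}\label{eq:ov}
 \sup_{g\notin E}\ov_D(A,gA)<\infty,\qquad \sup_W\ov_D(A,W)<\infty,
\end{equation}
where $W$ runs over the hyperplanes. The first bound is a standard consequence of malnormality. For the second, only finitely many $E$-orbits of hyperplanes come within $2D$ of $A$. If some $W$ stayed near a ray of $A$, then $h^jW$ would meet a fixed ball for infinitely many $j$. A nontrivial power of $h$ would then preserve $W$.

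We use relators of Ol'shanski\u{\i}'s form \cite{Ols93}. Pick $u\in H\setminus E$. Replacing $s$ by $su$ if necessary, assume $s\notin E$. Fix $k>\max\{240,12/\mu\}$, with $\mu$ from Theorem~\ref{thm:sc}. For large $M$ put
\[
 w=c_1h^{m_1}c_2h^{m_2}\cdots c_kh^{m_k},\qquad m_i=(k+i)M,\quad c_1=s,\quad c_2=\dots=c_k=u .
\]
The relation $w=1$ places $s$ in the image of $H$. Below, ``bounded'' means bounded independently of $M$.

Put $g_i=c_1h^{m_1}\cdots h^{m_{i-1}}c_i$ for $1\le i\le k$, and extend by $g_{i+k}=wg_i$ and $m_{i+k}=m_i$. Fix $x\in A$ and consider the segments
\[
 \sigma_i=[g_ix,g_ih^{m_i}x]\subseteq A_i:=g_iA .
\]
With $\tau=M\|h\|$, their lengths lie between $k\tau$ and $2k\tau$. Two lengths differ by at least $\tau$ unless the indices agree modulo $k$. The end of $\sigma_i$ is at bounded distance from the start of $\sigma_{i+1}$, and $A_i\ne A_{i+1}$. By \eqref{eq:ov}, the Gromov products at the junctions are bounded. For large $M$, the local-to-global principle shows that the $\sigma_i$ follow each other along an axis $\ell$ of $w$, at bounded distance from it, and that $\|w\|\ge k^2\tau$.

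Fix $D$. By \eqref{eq:ov} and convexity, $\ov_D(\ell,W)$ is bounded, uniformly over the hyperplanes $W$. We claim that, for large $M$,
\begin{equation}\label{eq:pieces}
 \ov_D(\ell,g\ell)\le12k\tau\le\frac{12}k\|w\|\qquad(g\notin\langle w\rangle).
\end{equation}
If the overlap is longer, then $g\ell$ passes at bounded distance from the whole of four consecutive segments $\sigma_{i-1},\dots,\sigma_{i+2}$. The segment $\sigma_i$ runs along the union of boundedly many segments $g\sigma_j$. By \eqref{eq:ov}, $A_i=gA_j$ for one of them. Again by \eqref{eq:ov}, $\sigma_i$ has bounded overlap with $g\sigma_{j\pm1}$, and $g\sigma_j$ has bounded overlap with $\sigma_{i\pm1}$. So the lengths of $\sigma_i$ and $\sigma_j$ differ by a bounded amount, and $i\equiv j\pmod k$.

The same argument gives $A_{i+1}=gA_{j'}$, with $j'=j\pm1$ and $j'\equiv i+1\pmod k$. Thus $j'=j+1$. The element $gw^{(j-i)/k}$ preserves both $A_i$ and $A_{i+1}$, so it is trivial by malnormality. This proves \eqref{eq:pieces}, and Theorem~\ref{thm:sc} applies.

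Let $\tilde Y$ be the smallest convex subcomplex containing $\ell$. It lies in a neighbourhood of $\ell$ whose radius depends only on $X$ \cite{Hag08}. In a hyperbolic space, the diameter of the projection of one convex set to another exceeds their overlap, for a suitable fixed $D$, by at most a constant. Hence all pieces have diameter at most $12\|w\|/k+O(1)$, which is less than $\|w\|/20$ for large $M$.

No hyperplane stays near a ray of $\ell$. So each hyperplane $\tilde U$ of $\tilde Y$ is crossed by $\ell$, and its carrier in $\tilde Y$ has bounded diameter. This carrier embeds in $Y$ when $M$ is large. The complement in $Y$ of the image of $\tilde U$ is homeomorphic to the region of $\tilde Y$ between $\tilde U$ and $w\tilde U$, which is convex and hence contractible. Theorem~\ref{thm:fw} now shows that $\bar\Gamma$ is cubulated.
\end{proof}

\subsection{The limit group}

\begin{theorem}\label{thm:tarski}
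Every non-cyclic torsion-free cubulated hyperbolic group $\Gamma$ has a simple non-amenable LEF quotient $G$ such that every proper nontrivial subgroup of $G$ is infinite cyclic and $C^*_rG$ is MF.
\end{theorem}

\begin{proof}
Mark $G_1=\Gamma$ by $S$, and enumerate $F\times F\times S$ as $(x_m,y_m,s_m)$, $m\ge1$. Let $r_0$ be the length of a nontrivial commutator in $\Gamma$. Suppose that $G_m$ is non-abelian, torsion-free, cubulated and $\delta_m$-hyperbolic, and put $r_m=\max\{r_{m-1},m\delta_m\}$. Let $H=\langle x_m,y_m\rangle$ if these elements do not commute in $G_m$, and $H=G_m$ otherwise. Obtain $G_{m+1}$ from Proposition~\ref{prop:step}, with $s=s_m$ and with $B$ the set of nontrivial elements of length at most $r_m$. The chosen commutator survives, so the induction continues.

The chain is lacunary. By Proposition~\ref{prop:limit}, its limit $G$ is LEF and $C^*_rG$ is MF. The group $G$ is torsion-free and non-abelian, and any two non-commuting elements generate it. Thus its proper subgroups are abelian.

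Let $a\in F$ be nontrivial in $G$, and choose $m$ with $|a|\le r_m$. By Theorem~\ref{thm:sc}(ii), the centraliser of $a$ in every later group, and hence in $G$, is the image of the cyclic group $C_{G_m}(a)$. So every proper subgroup of $G$ is cyclic. If a proper nontrivial subgroup were normal, its centraliser would be cyclic of index at most two. This is impossible in a torsion-free non-abelian group. Hence $G$ is simple.

It remains to prove non-amenability. Choose a $K(\Gamma,1)$ with one vertex and finitely many edges, say $d$. By Theorem~\ref{thm:sc}(iii), attaching one $2$-cell for each step gives a $K(G,1)$. A $2$-cycle in its universal cover is a boundary, and no $3$-cell involves a new $2$-cell. The boundary map is therefore injective on chains of new cells. Using $d+1$ orbits of them, we obtain an injective module map $(\C G)^{d+1}\to(\C G)^d$. Let $\Sigma$ be the union of the supports of its matrix entries. Comparing dimensions gives $(d+1)|\Phi|\le d\,|\Phi\Sigma|$ for every finite $\Phi\subseteq G$, so F{\o}lner's condition fails.
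\end{proof}

\section{A non-exact torsion group with strongly convergent representations}

We now alternate two kinds of Dehn filling. One gives an element finite order, and the other inserts a finite graph in the Cayley graph. A supply of labelled graphs is fixed at the outset, and we show that infinitely many of them remain available after each filling.

\subsection{The labelled graphs}
Let $\Lambda\le SL_2(\Z)$ be the free subgroup of finite index with basis $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$, $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$. For odd primes $p$, the resulting Cayley graphs of $SL_2(\mathbb F_p)$ are expanders by Selberg's theorem, and their girths and diameters are comparable to $\log p$; see \cite{Lub94}.

There are a sequence $(\Theta_j)_{j\in\N}$ of these graphs, with girths tending to infinity, and a reduced labelling of their edges by a finite alphabet $S$, such that:
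\begin{enumerate}[label=(L\arabic*)]
\item for each $i$, the label of any sufficiently long reduced path in $\Theta_i$ is the label of no other path in $\bigsqcup_j\Theta_j$;
\item no reduced path in $\Theta_j$ shorter than its girth has a label $vv$ with $v$ nonempty.
\end{enumerate}
Indeed, Osajda's labelling \cite[Theorem 2.7]{Osa20} gives (L1). Graphs of bounded degree have edge colourings, with boundedly many colours, in which no simple path reads a square \cite{AGHR02}. Refining the labelling by such a colouring gives (L2).

For $J\subseteq\N$, a \emph{$J$-path} in the Cayley graph of a marked group is a path whose label is read along a reduced path in some $\Theta_j$, $j\in J$.

\begin{definition}
Let $J$ be infinite. A marked cubulated hyperbolic group is \emph{$J$-admissible} if:
\begin{enumerate}[label=(A\arabic*)]
\item the $J$-paths are injective and are quasigeodesics with uniform constants;
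\item for each $D$ there is $L$ as follows. If two $J$-paths longer than $2L$ have initial vertices within distance $D$ and terminal vertices within distance $D$, then they become equal after deleting at most $L$ edges from each end of each.
\end{enumerate}
A subgroup $P$ is \emph{transverse to $J$} if, for each $D$, the $J$-paths with both endpoints within distance $D$ of a single coset $gP$ have bounded length.
\end{definition}

The free group $F(S)$ is $\N$-admissible, and admissibility passes to infinite subsets of $J$.

\begin{lemma}\label{lem:transverse}
Let $\Gamma$ be $J$-admissible.
\begin{enumerate}[label=(\roman*)]
\item If $g$ has infinite order, the maximal elementary subgroup $E(g)$ is transverse to a cofinite subset of $J$.
\item For $i\in J$, the labelling embeds $\pi_1\Theta_i$ in $\Gamma$ as a malnormal quasiconvex subgroup transverse to $J\setminus\{i\}$.
\end{enumerate}
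\end{lemma}

\begin{proof}
(i) By hyperbolicity and (A1), a long $J$-path with endpoints within $D$ of a coset has a long subpath with endpoints within $D_0$ of it, where $D_0$ is independent of $D$. After translation, it suffices to consider $J$-paths $p$ whose endpoints are within a fixed distance of $1$ and of a power of $g$. Apply (A2) to $p$ and $gp$. This gives $gp(t)=p(t+e)$ on an interval of length at least $|p|-2L$, where $|e|\le L$. As $g\ne1$, we have $e\ne0$. If $p$ is long, its label therefore contains a square of length at most $2L$. By (L2), this is excluded once we discard the graphs of girth at most $2L$.

(ii) By (A1), the universal cover of $\Theta_i$ embeds injectively and quasi-isometrically in the Cayley graph, as a tree $T$. So $P=\pi_1\Theta_i$ embeds as a quasiconvex subgroup, at finite Hausdorff distance from $T$. By (A2), a long $J$-path with endpoints near $gT$ shares a long subpath with $gT$. Thus (L1) gives transversality.

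If $P\cap gPg^{-1}$ is nontrivial, it is infinite, and the same argument gives a long path in $T\cap gT$. By (L1), its two projections to $\Theta_i$ agree. So $x=gx'$ for some vertices $x,x'\in T$ in one $P$-orbit, and $g\in P$.
\end{proof}

\subsection{Fillings preserve admissibility}
Let $P$ be an infinite almost malnormal quasiconvex subgroup of a cubulated hyperbolic group $\Gamma$. Then $\Gamma$ is hyperbolic relative to $P$. Let $\mathcal X$ be the cusped space of \cite{GM08}, a locally finite hyperbolic graph with a proper $\Gamma$-action which contains the Cayley graph.

\begin{theorem}\label{thm:fill}
There is $\delta$ such that, for each finite $B\subseteq\Gamma\setminus\{1\}$, some finite-index subgroup $\dot P\le P$ has the following property. If $N\lhd P$ has finite index, $N\le\dot P$ and $K=\ncl N$, then:
\begin{enumerate}[label=(\roman*)]
\item $\Gamma/K$ is hyperbolic and cubulated;
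\item $K\cap P=N$ and $K\cap B=\varnothing$;
\item $K\backslash\mathcal X$ is $\delta$-hyperbolic.
\end{enumerate}
\end{theorem}

Here (i) is Wise's malnormal special quotient theorem \cite{Wis21,AGM16}, (ii) is the Dehn filling theorem \cite{Osi07,GM08}, and (iii) is \cite[Proposition 2.3]{AGM09}; for groups with torsion see also the appendix to \cite{Ago13}. The last two results require $N$ to avoid a finite set, which is arranged by residual finiteness of $P$.

\begin{lemma}\label{lem:persist}
If $\Gamma$ is $J$-admissible and $P$ is transverse to $J$, then $\dot P$ can be chosen so that all these quotients $\Gamma/K$ are $J$-admissible.
\end{lemma}

\begin{proof}
By (A1) and transversality, the endpoints of $J$-paths have uniformly close projections to every coset of $P$. The distance formula \cite{Sis13} then shows that $J$-paths are uniform quasigeodesics in the coned-off Cayley graph, and hence in $\mathcal X$.

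Fix a large $\rho$. Enlarge $B$ to contain all nontrivial elements moving the identity vertex by at most $6\rho$ in $\mathcal X$. Since $K$ is normal, the projection $\mathcal X\to K\backslash\mathcal X$ is then isometric on every $\rho$-ball centred in $\Gamma$. So $J$-paths are local quasigeodesics in the $\delta$-hyperbolic space $K\backslash\mathcal X$. For large $\rho$ they are global quasigeodesics, with constants independent of $\rho$ and $N$. They are therefore quasigeodesics in the word metric of $\Gamma/K$ as well. Long $J$-paths have distinct endpoints by this estimate, and short ones by the local isometry. This proves (A1).

Consider two long $J$-paths in $\Gamma/K$ with endpoints within $D$. Delete from each end a number of edges bounded in terms of $D$. By stability of quasigeodesics, the remaining paths can be traversed together, in steps of length at most $\kappa$, while staying within distance $\kappa$ in $K\backslash\mathcal X$. Here $\kappa$ is independent of $D$, $\rho$ and $N$, so we may assume $\rho>3\kappa$.

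Lift the two paths to $\mathcal X$ with initial vertices within distance $\kappa$. If one pair of corresponding points is within distance $\kappa$, then the next pair lies in a $\rho$-ball centred in $\Gamma$, and so is within distance $\kappa$ too. By induction, this holds for the terminal vertices. As the action on $\mathcal X$ is proper, both pairs of endpoints are at bounded word distance. Apply (A2) in $\Gamma$ and project the common subpath.
\end{proof}

\subsection{Relative expanders}
The cover of $\Theta_i$ prescribed by Theorem~\ref{thm:fill} need not expand. We pass to a further cover which expands relative to it. Using the original generators of the graphs, identify $\pi_1\Theta_i$ with a finite-index subgroup of $\Lambda$.

\begin{lemma}\label{lem:relexp}
There is an absolute constant $C$ with the following property. Let $\dot P\lhd\Lambda$ have finite index $q$. For a sufficiently large prime $p$, let $N=\ker(\dot P\to SL_2(\mathbb F_p))$ and let $Y$ be the Cayley graph of $\Lambda/N$. Then the fibres of $\Lambda/N\to\Lambda/\dot P$ have size $|SL_2(\mathbb F_p)|$, and every map $f$ from $\Lambda/N$ to a Hilbert space satisfies
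\begin{equation}\label{eq:poincare}
 \sum_y\|f(y)-\bar f(y)\|^2\le C\sum_{yy'\text{ edge of }Y}\|f(y)-f(y')\|^2,
\end{equation}
where $\bar f(y)$ is the average of $f$ over the fibre of $y$.
\end{lemma}

\begin{proof}
For large $p$, the group $SL_2(\mathbb F_p)$ has no proper normal subgroup of index at most $q$. Hence $\Lambda/N=\Lambda/\dot P\times SL_2(\mathbb F_p)$. The scalar functions with $\bar f=0$ form a sum of representations $\theta\otimes\pi$, where $\dim\theta\le q$ and $\pi$ is a nontrivial irreducible representation of $SL_2(\mathbb F_p)$. We may assume $\dim\pi\ge(p-1)/2\ge2q$.

Suppose that both generators of $\Lambda$ move a unit vector of $\theta\otimes\pi$ by at most $\eps$. Let $\omega$ be its reduced density matrix on the space of $\pi$. Conjugation by either generator moves $\omega$ by at most $2\eps$ in trace norm. By the Powers--St{\o}rmer inequality, it moves the Hilbert--Schmidt unit vector $\omega^{1/2}$ by at most $\sqrt{2\eps}$. As $\omega$ has rank at most $q$, the component of $\omega^{1/2}$ along the scalars has squared norm at most $q/\dim\pi\le1/2$. The scalars are the only invariant vectors of $\pi\otimes\bar\pi$. Expansion of the Cayley graphs of $SL_2(\mathbb F_p)$ therefore bounds $\eps$ below by an absolute positive constant. This proves \eqref{eq:poincare} for scalar functions. Sum over coordinates for the general case.
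\end{proof}

\subsection{The construction}

\begin{theorem}\label{thm:torsion}
There is a finitely generated residually finite torsion group $G$ which does not embed coarsely into Hilbert space, and whose regular representation is a strong limit of finite-dimensional unitary representations of $G$ with finite image.
\end{theorem}

\begin{proof}
We construct $J_m$-admissible groups $G_m$, starting from $G_1=F(S)$ and $J_1=\N$. Suppose that $G_m$ is given and that the earlier representations $\pi_1,\dots,\pi_{m-1}$ factor through it. Choose an $m$-model $\pi_m$ of $G_m$, and let $K_m$ be the intersection of the kernels of $\pi_1,\dots,\pi_m$ in $G_m$. It has finite index. Choose $r_m\ge\max\{r_{m-1},m\delta_m\}$, with $r_0=0$, greater than the diameters of all graphs inserted so far.

We define $G_{m+1}=G_m/\ncl N$ by Theorem~\ref{thm:fill} and Lemma~\ref{lem:persist}. We take $B$ to contain the nontrivial elements of length at most $r_m$, and shrink $\dot P$ so that $\dot P\le K_m$. Then $\pi_1,\dots,\pi_m$ factor through $G_{m+1}$. The subgroup $P$ depends on the parity of $m$.

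For odd $m$, let $g$ be the first element, in a fixed enumeration of $F$, which has infinite order in $G_m$. Take $P=E(g)$, which is almost malnormal and quasiconvex, and take $J_{m+1}$ from Lemma~\ref{lem:transverse}(i). Any permitted $N$ makes $g$ a torsion element.

For even $m$, choose $i\in J_m$ and put $P=\pi_1\Theta_i$ and $J_{m+1}=J_m\setminus\{i\}$. The vertex set of the tree $T\subseteq G_m$ from Lemma~\ref{lem:transverse}(ii) is a finite union of distinct cosets $Pv_a$. By separability of $P$, these have disjoint images in some finite quotient of $G_m$. Shrink $\dot P$ so that it lies in the kernel of that quotient and is normal in $\Lambda$. Take $N$ from Lemma~\ref{lem:relexp}, with $p>m$. The cosets remain disjoint in $G_{m+1}$, and $P/N$ embeds. Hence the finite graph $Y_m=N\backslash T$ maps injectively into the Cayley graph of $G_{m+1}$. By the choice of the later radii, it maps injectively into that of the limit $G$.

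The odd steps make $G$ a torsion group. The chain is lacunary and every $\pi_m$ factors through $G$, so Proposition~\ref{prop:limit} gives strong convergence. If $g\ne1$, then $\|\pi_m(g)-1\|\to\|\lambda_G(g)-1\|>0$. Thus $G$ is residually finite.

Suppose that $f$ is a coarse embedding of $G$ into Hilbert space. After rescaling, it is $1$-Lipschitz. The graph $Y_m$ has twice as many edges as vertices. By \eqref{eq:poincare}, the mean of $\|f-\bar f\|^2$ over some fibre is at most $2C$. At least half of that fibre is therefore mapped into a ball of radius $2\sqrt C$. Preimages of such balls have uniformly bounded diameter in $G$, hence uniformly bounded cardinality. This contradicts the fact that the sizes of the fibres tend to infinity.
\end{proof}

If $C^*_rG$ were exact, then $G$ would embed coarsely into Hilbert space \cite{Oza00}. This completes the proof of Theorem~\ref{intro:torsion}.

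\end{document}
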